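\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Spontaneous stochasticity for 2D Navier-Stokes]{Spontaneous stochasticity for the two-dimensional Navier-Stokes equations with discretely self-similar data}
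\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a discretely self-similar initial velocity, smooth away from the origin, for which the Cauchy problem for the unforced two-dimensional Navier-Stokes equations has a random answer. If the datum is smoothed at the scale $\lambda^{-n}$ and perturbed at that scale by a small noise, the solutions converge in law as $n\to\infty$. The limit law does not depend on the noise, has no atoms, and is carried by solutions with this one datum. The scaling acts on it as a mixing system of positive entropy. This follows from a universality theorem: up to an arbitrarily small error, every orientation-preserving embedding of a disc into itself is the action of the scaling on an attracting surface of solutions. The datum is a sum of disjoint circular vortices, which alternate long periods of linear instability with long periods of diffusion. Only the time integral of the trace-free stress, a single complex number, passes from one scale to the next.
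\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns the Cauchy problem
\begin{equation}\label{NS}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\quad \div u=0\quad\text{in }\R^2\times(0,\infty),\qquad u(\cdot,0)=u_0,
\end{equation}
with no external force. For $\lambda>1$ and a rotation $R$, the transformation
\begin{equation}\label{scaling}
(\cS u)(x,t)=\lambda R^{-1}u(\lambda Rx,\lambda^2t)
\end{equation}
takes solutions to solutions. With $R=I$, a datum or a solution is self-similar if it is invariant for all $\lambda$, and discretely self-similar (DSS) if it is invariant for one $\lambda$.

Such data have size $|x|^{-1}$ and infinite energy near the origin, so the classical uniqueness theorem does not cover them. Small data are covered by \cite{KT}. For a point vortex of any strength, the Oseen vortex is the unique solution, and it attracts all flows with integrable vorticity and the same circulation \cite{GW}. For general large self-similar data, existence was proved by Gui, Liu and Xie \cite{GLX} and by Albritton, Guillod, Korobkov and Ren \cite{AGKR}, following the three-dimensional theorem of Jia and \v{S}ver\'ak \cite{JS14}. The DSS case is treated in \cite{GLX2}. The computations in \cite{AGKR} show three self-similar solutions for one datum.

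In three dimensions, the scenario of \cite{JS15} has led to non-uniqueness of Leray--Hopf solutions, first with a force \cite{ABC} and then without one. There are computer-assisted proofs \cite{HWY,CIJP}, an analytic proof by Hou, Qin, Song and Zhang \cite{HQSZ}, and another by Buckmaster, Coiculescu and Li which uses an unstable Floquet mode of a DSS flow (see \cite[\S1.2]{CIJP}). For non-uniqueness in $BMO^{-1}$ see \cite{CP}.

This raises the question of what a large critical datum does determine. One proposal, going back to Lorenz \cite{Lorenz} and known as \emph{spontaneous stochasticity}, is that it determines a probability law. Regularized and randomly perturbed problems should converge to a random solution whose law is independent of the perturbation; see \cite{Mai,BMEG}. This has been proved for singular ordinary differential equations and lattice models whose renormalized dynamics is chaotic \cite{DMR,MR}. To our knowledge it has not been proved for the Navier-Stokes equations. We prove it for \eqref{NS}.

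\subsection{Main results}
The following class corresponds to the estimates in \cite{GLX2}.

\begin{definition}\label{def}
A solution with datum $u_0$ is a smooth solution of the equations in \eqref{NS} for $t>0$ such that
\[
\|u(t)-e^{t\Delta}u_0\|_{L^p}\le Ct^{\frac1p-\frac12}\qquad\text{for } t>0,\ 1\le p\le\infty .
\]
Convergence of solutions means locally uniform convergence in $\R^2\times(0,\infty)$.
\end{definition}

The noise will be a random stress. For a symmetric trace-free tensor field $S$, let $\cB S=-\mathbb P\div S$, where $\mathbb P$ is the Leray projection. Define the separable Banach space
\[
X=\{S\in L^1:\ \cB S\in L^1\cap C_0\},\qquad \|S\|_X=\|S\|_{1}+\|\cB S\|_{1}+\|\cB S\|_{\infty}.
\]

\begin{theorem}[Spontaneous stochasticity]\label{main}
There exist $\lambda>1$, $r_0>0$, a divergence-free $\lambda$-DSS datum $u_0\in C^\infty(\R^2\setminus\{0\})$, and a probability measure $\mathbf P$ on the solutions with datum $u_0$, with the following properties. Here $\cS$ is \eqref{scaling} with $R=I$.
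\begin{itemize}
\item[(i)] $\mathbf P$ has no atoms. It is invariant under $\cS$, mixing, and of positive entropy. Its support is compact, and DSS solutions are dense in it.
\item[(ii)] Let $S$ be a random element of $X$ with $\|S\|_X<r_0$, whose law is absolutely continuous with respect to some Gaussian measure of full support. Let $u^n$ be the unique bounded mild solution with initial velocity
\[
u^n_0(x)=\lambda^n\,(e^{\Delta}u_0+\cB S)(\lambda^nx).
\]
Then $u^n$ is global, $\|u_0^n-u_0\|_{L^p}\to0$ for $1\le p<2$, and $u^n$ converges in law to $\mathbf P$.
\item[(iii)] Almost surely, $\frac1n\sum_{k<n}\delta_{\cS^ku^0}$ converges weakly to $\mathbf P$.
\end{itemize}
\end{theorem}

We deduce this from the fact that the scaling can act as an essentially arbitrary planar map.

\begin{theorem}[Universality]\label{univ}
Let $D$ be an open disc centered at $0$, and let $g$ be a smooth diffeomorphism of $\R^2$, equal to the identity outside a compact set, with $g(\overline D)\subset D$. Let $k\ge2$ and $\delta>0$. Then there exist a transformation \eqref{scaling} with $R$ of finite order, a divergence-free datum $u_0\in C^\infty(\R^2\setminus\{0\})$ invariant under it, and a diffeomorphism $\tilde g$ with $\|\tilde g-g\|_{C^k}<\delta$ and $\tilde g(\overline D)\subset D$, such that the following hold.
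\begin{itemize}
\item[(i)] There is a $C^k$ embedding $q\mapsto V_q$ of $\overline D$ into $e^\Delta u_0+(L^1\cap C_0)$ such that the solution with $u(1)=V_q$ satisfies $(\cS u)(1)=V_{\tilde g(q)}$.
\item[(ii)] For $q\in\bigcap_n\tilde g^n(\overline D)$, this solution extends to a solution $u_q$ with datum $u_0$. The map $q\mapsto u_q$ is a homeomorphism onto its image, and $\cS u_q=u_{\tilde g(q)}$.
\item[(iii)] There are a ball $\mathcal U\subset X$ centered at $0$ and a $C^1$ map $\pi:\mathcal U\to D$ with $|\pi|<\delta$, whose differential is onto. For $S\in\mathcal U$, the solution with $u(1)=e^\Delta u_0+\cB S$ is global and satisfies
\[
\|(\cS^nu)(1)-V_{\tilde g^n(\pi S)}\|_{L^1\cap L^\infty}\le C2^{-n}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
Since $u^n=\cS^nu^0$, Theorem \ref{main} also describes long-time behavior. Almost surely, the solution with the bounded datum $e^\Delta u_0+\cB S$ is not asymptotic to any self-similar or DSS solution. Thus the analogue of the convergence theorem of \cite{GW} fails, and a statistical law replaces it.
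\end{remark}

\begin{remark}
Our datum is DSS with a very large factor $\lambda$; we do not obtain a homogeneous one. The viscosity is fixed, and the regularization being removed is that of the datum. The noise may be arbitrarily small, but we do not treat large noise.
\end{remark}

\begin{remark}
Several ideas come from earlier work. The use of a chaotic attractor of the renormalized flow to produce a universal law is from \cite{DMR}. The time-integrated stress governs the asymptotics of decaying flows \cite{FM,Bra}, and it is the quantity transmitted between scales in \cite{HQSZ}. Unstable circular vortices are the basis of \cite{Vishik,ABC}, and ours has the long-wave instability of Kolmogorov flow \cite{MS}. Formula \eqref{K} is an eddy viscosity computation in the spirit of \cite{Kra}. Lemma \ref{words} is an argument of the type used in \cite{AC,Tur}.
\end{remark}

\subsection{Main difficulties and the key ideas}
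An instability shows that solutions separate, but it says nothing about where they go. For Theorem \ref{main} we need an attracting set, in a function space without symmetry restrictions, and we need to know the dynamics on it with two derivatives. We do not know the number of unstable modes of any large DSS solution, nor any nonlinear coefficient.

We therefore build the datum from widely separated \emph{stages}. Each stage begins with a long piece of an unstable log-periodic vortex. This amplifies a small perturbation and aligns it with a finite-dimensional space of dominant modes. The vortex is then cut off, and the flow diffuses for a long time. After this, only
\[
F=\int\!\!\int(u_1+iu_2)^2\,dx\,dt\in\C
\]
is left at leading order, and $F$ seeds the next stage. When amplification and decay balance, the map from one stage to the next converges to a smooth map with values in a plane. All other directions are contracted.

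The main difficulty is to show that this planar map is non-degenerate. We first prove that the dominant modes, and their adjoints, have non-zero multipole moments. Otherwise the Biot--Savart law would act as a Volterra operator, which cannot sustain rapid growth. A weak distant vortex then converts the history of the multipole into a contribution to $F$. Finally, the $L^1$ bound for the vorticity shows that this contribution grows only like a power of the logarithm of the input, so it cannot be linear. A non-degenerate nonlinear map, together with the similarities of the plane, generates the required diffeomorphisms approximately.

Section \ref{sec2} constructs the unstable vortex, and Section \ref{sec3} studies the flow after the cut-off. The stages are assembled in Section \ref{sec4}, and both theorems are proved in Section \ref{sec5}.

\section{The stress formulation and an unstable vortex}\label{sec2}

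\subsection{The stress formulation}
We identify $\R^2$ with $\C$ and write $z=x_1+ix_2$, $u=u_1+iu_2$ and $\partial=\frac12(\partial_1-i\partial_2)$. A symmetric trace-free tensor is identified with the complex number $2(S_{11}+iS_{12})$. Then $\cB S=-\mathbb P\partial S$, the vorticity of $\cB S$ is $-2\Im\partial^2S$, and \eqref{NS} reads $\partial_tu-\Delta u=\cB(u^2)$.

A \emph{vortex} is a field of the form $\Omega(|x-a|)(x-a)^\perp$. The heat flow of a vortex is a vortex. Every vortex $v$ satisfies $\cB(v^2)=0$, and $\int v^2=0$ if $v\in L^2$. Hence, if $v=\sum v_i$ is a sum of heat flows of vortices, then $u=v+\cB S$ solves the equations provided that
\begin{equation}\label{S}
\partial_tS-\Delta S=2v\,\cB S+(\cB S)^2+\Sigma,\qquad \Sigma=\sum_{i\ne j}v_iv_j .
\end{equation}
We use the scale-invariant and translation-invariant norms
\[
\|S\|_t=t^{-1}\|S\|_1+t^{-1/2}\|\cB S\|_1+t^{1/2}\|\cB S\|_\infty,\qquad |f|_t=\|f\|_1+t\|f\|_\infty .
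\]
Numerical subscripts always denote Lebesgue norms. The kernel of $e^{t\Delta}\cB$ is bounded by $C(|x|+\sqrt t)^{-3}$. Thus, for $t'<t$,
\begin{equation}\label{heat}
\begin{gathered}
\|e^{(t-t')\Delta}S\|_t\le C\frac{t'}t\|S\|_{t'},\qquad
\|e^{(t-t')\Delta}f\|_t\le\frac{C|f|_{t'}}{\sqrt{t(t-t')}},\\
|v\,\cB S|_t\le\sqrt t\,\|v\|_\infty\|S\|_t .
\end{gathered}
\end{equation}
For a nonnegative function $\phi$ on an interval $I$, let $[\phi]_I$ be the sum of its suprema over the sets $I\cap[2^j,2^{j+1}]$, $j\in\mathbb Z$. We write $G_t$ for the heat kernel.

For large parameters $\beta$ and $\sigma$, let
\[
\bar u_0=\sigma\beta^2\cos(\beta\log|x|)\frac{x^\perp}{|x|^2},\qquad\bar v=e^{t\Delta}\bar u_0,\qquad\lambda_0=e^{2\pi/\beta}.
\]
Then $\bar v$ is a $\lambda_0$-DSS solution. Consider the linear equation
\begin{equation}\label{lin}
\partial_tS-\Delta S=2v\,\cB S+f .
\end{equation}
Let $U(t,t')$ be its propagator for $v=\bar v$, and define $\cT S=(U(\lambda_0^2,1)S)(\lambda_0\,\cdot)$ on $X$. This operator is the sum of the rescaled heat flow, whose spectral radius is at most $\lambda_0^{-2}$, and a Duhamel term, which is compact because $\bar v$ vanishes at infinity. We write the spectral radius of $\cT$ as $\lambda_0^{2\gamma}$.

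\begin{lemma}\label{linest}
Let $S$ solve \eqref{lin} on an interval $I$ with left endpoint $t_0$.
\begin{itemize}
\item[(i)] If $[\sqrt t\|v\|_\infty]_I\le K$, then $\sup_It\|S\|_t\le C(K)\big(t_0\|S\|_{t_0}+[t|f|_t]_I\big)$.
\item[(ii)] If $[\sqrt t\|v-\bar v\|_\infty]_I\le K$ and $\gamma'>\gamma$, then
\[
\sup_It^{-\gamma'}\|S\|_t\le C(K,\gamma')\big(t_0^{-\gamma'}\|S\|_{t_0}+[t^{-\gamma'}|f|_t]_I\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{heat}, the equation is well posed on each dyadic interval, with uniform bounds. Apply Duhamel's formula, with the heat flow in (i) and with $U$ in (ii). Then use the discrete Gronwall inequality over the dyadic intervals.
\end{proof}

In (i) we may also take $t_0=0$ and $S(0)=q\delta_{x_0}$, with $|q|$ in place of $t_0\|S\|_{t_0}$. The nonlinear problems below are solved by this lemma and contraction. These arguments remain valid when the entries of the tensor $S$ are complexified. Consequently the solutions depend analytically on their parameters, and the uniform convergence obtained in this way includes all derivatives.

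\subsection{Instability}
Write $\bar v=\sigma t^{-1}\Omega(r,s)x^\perp$, where $r=|x|/\sqrt t$ and $s=\log t$. The function $\Omega$ is smooth, periodic in $s$, and independent of $\sigma$. It satisfies $|\partial_r^j\Omega|\le C(\beta,j)\br r^{-2-j}$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{profile}
With $a(r)=r^{-2}e^{-1/r^2}$, we have
\[
\big|\Omega(\beta r,s)-a(r)\cos\big(\beta\log(\beta r)+\beta s/2\big)\big|\le C\beta^{-1}\br r^{-2},
\]
where $C$ is an absolute constant.
\end{lemma}

A solution of the equations linearized at $\bar v$, with vorticity $t^{-1}f(r,s)e^{im\theta}$, satisfies
\begin{equation}\label{mode}
\partial_sf=\big(\Delta_m+\tfrac12r\partial_r+1\big)f+\sigma A_m(s)f,\qquad A_m=-im\big(\Omega-b\,\Delta_m^{-1}\big).
\end{equation}
Here $b=\Omega_{rr}+3\Omega_r/r=O(\br r^{-4})$, and
\[
\Delta_m^{-1}f(r)=-\frac1{2m}\int_0^\infty\min(r/\rho,\rho/r)^mf(\rho)\,\rho\,d\rho .
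\]
We call $m$ the angular mode.

\begin{proposition}\label{unstable}
There exist $\beta$ and $m_1$ such that, for all large $\sigma$, we have $\gamma\ge2\sigma$. Moreover, eigenvalues of $\cT$ of maximal modulus occur only in modes $3\le m\le m_1$.
\end{proposition}

\begin{proof}
We work in $\mathcal H=L^2(\br r^2r\,dr)$. For $m\ge1$ the operator $mb\Delta_m^{-1}$ is compact, and the Cauchy--Schwarz inequality bounds its norm by $C(\beta)m^{-1/2}$.

\textbf{Step 1: The inviscid spectrum.}
The spectrum of $A_m(s)$ in $\Re\nu>0$ consists of eigenvalues. Put $W=\nu+im\Omega$ and $\Delta_m^{-1}f=rW\eta$. The eigenvalue equation becomes
\begin{equation}\label{Ray}
(r^3W^2\eta')'=(m^2-1)rW^2\eta,
\end{equation}
with $\eta=O(r^{m-1})$ at zero and $\eta=O(r^{-m-1})$ at infinity. Multiplying by $\bar\eta$ shows that $W^2$ has mean zero for a positive measure. Taking real and imaginary parts, as in Howard's semicircle theorem, we obtain for large $\beta$
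\begin{equation}\label{How}
|\nu|\le m\sup|\Omega|\le m/2 .
\end{equation}

Equation \eqref{Ray} keeps its form when $r$ is replaced by $\beta r$. In the variable $\log r$ it is the system
\[
\dot\eta=W^{-2}p,\qquad\dot p=(m^2-1)W^2\eta-2p .
\]
Fix $m\ge2$, and let $\nu$ range over a compact subset of $\Re\nu>0$. By Lemma \ref{profile}, $W$ is uniformly close to $\nu$ when $|\log r|$ and $\beta$ are large. The system with $W=\nu$ has the exponents $\pm m-1$. So the solutions decaying at either end form lines which are analytic in $\nu$ and close to the corresponding eigenlines there.

On bounded intervals of $\log r$, the coefficients $W^{\pm2}$ converge weakly to the averages of $(\nu+ima\cos\varphi)^{\pm2}$ over $\varphi$, and hence the fundamental matrices converge uniformly. It follows that the normalized Wronskian of the two decaying solutions converges to the Wronskian $\mathcal W(\nu)$ of the averaged system. The convergence is locally uniform in $\nu$ and uniform in $s$.

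For $\nu=m\mu$ with $\mu>0$, the averaged system is the Euler--Lagrange equation of
\[
\int_0^\infty\Big(\frac{(\mu^2+a^2)^{3/2}}{\mu}\,r^3\eta'^2+(m^2-1)\big(\mu^2-\tfrac12a^2\big)r\eta^2\Big)dr .
\]
Relative to $\int r\eta^2dr$, this form has positive essential spectrum, and the bottom of its spectrum is continuous in $\mu$. The form is positive definite for $\mu=1$. For $\mu=1/4$ and large $m$ it takes negative values, because $\max a^2/2=1/(2e^2)>1/16$.

Fix such an $m=m_0\ge12$. Then $\mathcal W\not\equiv0$, and $\mathcal W$ has a real zero larger than $3$. By \eqref{How} and Hurwitz's theorem we can fix $\alpha\in(2,3)$ and $\beta$ so that, for every $s$, the operator $A_{m_0}(s)$ has no spectrum on $\Re\nu=\alpha$ and has some to the right of this line.

\textbf{Step 2: A quadratic form.}
Let $B=A_{m_0}(s)-\alpha$, and let $P_\pm$ be its spectral projections for $\pm\Re\nu>0$. Define
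\[
H=\int_0^\infty\big(P_+^*e^{-tB^*}e^{-tB}P_+-P_-^*e^{tB^*}e^{tB}P_-\big)dt .
\]
This operator is smooth and periodic in $s$, and positive on the range of $P_+$. It satisfies
\[
HB+B^*H=P_+^*P_++P_-^*P_-\ge\tfrac12 .
\]
Modulo compact operators, $P_+=0$ and $B+\alpha$ is skew-adjoint. Hence $H+\frac1{2\alpha}$ is compact. We replace this compact part by its compression to a large finite-dimensional subspace of $C_c^\infty(0,\infty)$. We keep the name $H$, and the lower bound becomes $\frac14$.

Let $\mathcal L=\Delta_m+\frac12r\partial_r+1$. We have $\Re(\mathcal Lf,f)\le C\|f\|^2$. In the finite-rank part of $H$ we can move $\mathcal L$ onto the test functions. Therefore $\Re(H\mathcal Lf,f)\ge-C\|f\|^2$, and solutions of \eqref{mode} satisfy
\[
\frac d{ds}(Hf,f)\ge2\alpha\sigma(Hf,f)+\Big(\frac\sigma4-C\Big)\|f\|^2\ge2\alpha\sigma(Hf,f)
\]
for large $\sigma$. So some solution with initial value in $C_c^\infty(0,\infty)$ grows in $\mathcal H$ at least like $e^{2\sigma s}$.

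For $m=1,2$ we repeat the construction with $\alpha=3/2$. By \eqref{How}, $H$ is now negative definite, and the same inequality bounds the growth rate by $3\sigma/2$. For $m=0$, and for $m>m_1$ with $m_1$ depending only on $\beta$, the energy estimate bounds the rate by $\sigma+C$.

\textbf{Step 3: Return to $X$.}
Treat the nonlocal term of \eqref{mode} as a source. By the maximum principle, the remaining equation increases $\sup\br r^j|f|$ at most at a rate $C_j$, independent of $\sigma$ and $m$. Since $m\Delta_m^{-1}f/r$ is the radial velocity up to a unit factor, the source is $O(\sigma\br r^{-3}\|S\|_t)$. Thus the $\mathcal H$ norm grows no faster than $\max(e^{Cs},\|S\|_t)$.

The initial vorticity $\omega$ in Step 2 has vanishing moments of order less than $m_0$. So it comes from the element $S=-\frac i2\partial^{-2}\omega$ of $X$, and $\gamma\ge2\sigma$ follows. Conversely, consider an eigenvector for an eigenvalue of maximal modulus. Its vorticity is non-zero, and it is bounded by parabolic regularity. Duhamel's formula from $s=-\infty$ shows that it lies in $\mathcal H$. The upper bounds of Step 2 now exclude $m\le2$ and $m>m_1$.
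\end{proof}

\subsection{Multipoles of the dominant modes}
Fix a radial cut-off $\chi\in C_c^\infty$, equal to one near $0$. For the heat flow of $\chi\bar u_0$ and $s\le0$, equation \eqref{mode} holds with other functions $\Omega$ and $b$. In both cases $|b|\le C_0\br r^{-4}$, with $C_0$ independent of $\sigma$. We treat \eqref{mode} and its transpose together, in the form
\begin{equation}\label{pm}
\pm\partial_sf=\big(\Delta_m\pm\tfrac12r\partial_r+\tfrac{1\pm1}2-im\sigma\Omega\big)f+im\sigma\,b_1\Delta_m^{-1}(b_2f).
\end{equation}
Here $(b_1,b_2)=(b,1)$ for the upper sign and $(1,b)$ for the lower sign.

\begin{lemma}\label{multipole}
Let $\sigma$ be large and $3\le m\le m_1$. Let $f\not\equiv0$ solve \eqref{pm} for $\pm s\le0$. Assume $|f|\le Ce^{\gamma s}$ for the upper sign and $|f|\le Ce^{-\gamma s}\br r^2$ for the lower sign. Then $|b_2f|\le Ce^{\pm\gamma s}\br r^{-m-4}$, and
\[
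N(s)=\int_0^\infty r^{m+1}b_2f\,dr\not\equiv0 .
\]
\end{lemma}

\begin{proof}
Suppose that the last term of \eqref{pm} is $O(e^{\pm\gamma s}\br r^{-j})$. Then so is $f$, by Duhamel's formula from $s=\mp\infty$ and the maximum principle, provided that $\gamma>C_j$. Each use of this observation gains at least one power of $r$, until $\Delta_m^{-1}(b_2f)=O(r^{-m})$. This proves the first claim.

Suppose that $N\equiv0$. Then
\begin{equation}\label{Vol}
|m\Delta_m^{-1}(b_2f)(r)|\le\frac12\int_r^\infty(\rho/r)^m|b_2f|\,\rho\,d\rho,
\end{equation}
and the iteration continues up to any fixed power $j$. Let $w=(1+r^2/\epsilon^2)^{j/2}$.

For $\epsilon\le r\le\rho$ we have $w(r)/w(\rho)\le(r/\rho)^{j/2}$ and $|b_1(r)b_2(\rho)|\le C_0r^{-2}$. We use these bounds in \eqref{Vol} when $r\ge\epsilon$. When $r\le\epsilon$ we use instead $|\Delta_m^{-1}\phi|\le r^2\sup|\phi|/(m^2-4)$. Together they give
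\[
\sup w\,|mb_1\Delta_m^{-1}(b_2f)|\le C\Big(\frac1{j-2m-4}+2^{j/2}\epsilon^2\Big)\sup w|f|\le\sup w|f|,
\]
if $j$ is large and then $\epsilon$ is small. Neither choice depends on $\sigma$.

The local part of \eqref{pm} increases $\sup w|f|$ at most at a rate $C(j,\epsilon)$. Hence the finite number $K=\sup_{r,s}e^{\mp\gamma s}w|f|$ satisfies $K\le\sigma K/(\gamma-C(j,\epsilon))$. Since $\gamma\ge2\sigma$, this forces $K=0$ for large $\sigma$, a contradiction.
\end{proof}

We now fix $\sigma$. Let $E\subset X$ be the finite-dimensional real spectral subspace of $\cT$ for the eigenvalues of maximal modulus. Let $d+1$ be the size of the largest Jordan block in $E$, and put $\mu_n=n^d\lambda_0^{2n\gamma}$. Along a subsequence, to which $n$ is restricted from now on,
\[
\mu_n^{-1}\cT^n\to P\ne0 .
\]
The operator $P$ commutes with rotations. It has the form $\sum e_i\otimes l_i$, where the $e_i$ and $l_i$ are combinations of eigenvectors of $\cT$ and of its adjoint, with eigenvalues of maximal modulus. From now on $m\ge3$ is the lowest mode in which $P\ne0$.

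Let $h$ be a smooth vortex centered at $0$ with $h-\bar u_0=O(|x|^{-3})$ at infinity. Since $h-\bar u_0\in L^1$, we have $\sqrt t\|e^{t\Delta}h-\bar v\|_\infty\le Ct^{-1/2}$. Consider \eqref{lin} with $v=e^{t\Delta}h$ and $f=0$, as a perturbation of the equation with $v=\bar v$. By Lemma \ref{linest}(ii), the $E$-component of the Duhamel integral converges at infinity. This gives a bounded map $\Pi_h:X\to E$ and $c_0\in(0,1/4)$ such that
\begin{equation}\label{Lev}
\|S(t)-U(t,1)\Pi_hS(1)\|_t\le Ct^{\gamma-c_0}\|S(1)\|_X\qquad(t\ge1).
\end{equation}
Put $P_h=P\Pi_h$. Given a point $x_0$, let $J(q)\in X$ be the value at $t=1$ of the solution of the same equation with $S(0)=q\delta_{x_0}$. The map $J:\C\to X$ is real-linear.

\begin{lemma}\label{entry}
There is an injective real-linear map $\iota$ from $\C$ to the range of $P$, with the following properties.
\begin{itemize}
\item[(i)] Rotation by $\theta$ takes $\iota(q)$ to $\iota(e^{\pm im\theta}q)$, for one fixed sign.
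\item[(ii)] One can choose $h$ and $x_0$, with $h=0$ near $x_0$, so that a positive multiple of $P_hJ$ is as close to $\iota$ as we wish.
\end{itemize}
\end{lemma}

\begin{proof}
Transport the functionals $l_i$ in time, so that their values on solutions of the linear equation with background $\bar v$ are constant. They vanish on the kernel of $\cB$, where the evolution is the heat flow. They are bounded on $L^1$, since $U(t,t')$ maps $L^1$ into $X$.

Hence a component of $l_i$ in a mode $m'\ge3$ is the pairing of the vorticity with a function $\phi$ of at most quadratic growth. Its radial part solves \eqref{pm} with the lower sign. By Lemma \ref{multipole}, the last term of that equation is $-\frac i2\sigma Nr^{-m'}+O(r^{-m'-1})$. One more application of the maximum principle shows that the radial part equals
\[
c(s)r^{-m'}+O(r^{-m'-1}),\qquad\text{where}\quad -c'=\tfrac12m'c-\tfrac i2\sigma N .
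\]
In particular $c\not\equiv0$. Differentiating the equation shows in the same way that this expansion may be differentiated twice in $r$. Choose $t_0$ so that $c(\log t_0)\ne0$ for one component in mode $m$. Here the $e_i$ are taken linearly independent.

First let $h=\bar v(t_0)$. The solution that defines $J$ is then $U(t+t_0,t_0)(q\delta_{x_0})$, and the time shift does not affect the leading term in \eqref{Lev}. Thus
\[
P_hJ(q)=-2\sum_i\Im\big(q\,\partial^2\phi_i(x_0,t_0)\big)\,e_i,
\]
where $\phi_i$ is the real function that represents $l_i$. Let $x_0\to\infty$ along the positive real axis. Mode $m'$ contributes $O(x_0^{-m'-2})$. Therefore $x_0^{m+2}P_hJ(q)$ converges to $\iota(q)=\Re(qe)$, where $e\ne0$ is a vector of mode $\pm m$ in the complexification of $E$. This map is injective and satisfies (i).

Now fix a large $x_0$, and cut $h$ off on an annulus of width $\epsilon$ through $x_0$. This changes $\sqrt t\,e^{t\Delta}h$ by at most $C\min(\sqrt t,\epsilon/\sqrt t)$. By Lemma \ref{linest}, the change in $P_hJ$ tends to zero with $\epsilon$.
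\end{proof}

\section{Leaving the unstable vortex}\label{sec3}

\subsection{Exit solutions}
A \emph{configuration} $\cC$ consists of the vortex $\chi\bar u_0$ and finitely many vortices $\nabla^\perp\psi_i$, with $\psi_i\in C_c^\infty$, supported in pairwise disjoint discs. It is \emph{balanced} if its total angular momentum $\int x\times u_0$ vanishes. We consider \eqref{S} for the heat flow $v$ of $\cC$. Put
\[
\varpi(t)=\min(t^{\gamma+1/4},t^{-1}),\qquad\|f\|_*=\big[\,|f|_t/\varpi\,\big]_{(0,\infty)} .
\]
By Lemma \ref{linest}, equation \eqref{lin} has a unique solution satisfying
\begin{equation}\label{glob}
\sup_t\|S\|_t/\varpi(t)\le C\|f\|_*,
\end{equation}
provided that $\sup_{t\le1}\|v-\bar v\|_\infty$ and $[\sqrt t\|v\|_\infty]_{[1,\infty)}$ are finite. The constant depends only on these two quantities.

\begin{lemma}\label{exit}
For each $\zeta\in E$, equation \eqref{S} has a unique global solution $S_{\cC,\zeta}$ with $\|S-U(t,1)\zeta\|_t=O(t^{\gamma+1/4})$ as $t\to0$. If $u$ is its velocity, then
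\[
F_\cC(\zeta)=\int_0^\infty\!\!\int u^2\,dx\,dt
\]
is real-analytic in $\zeta$, and $t\|S-F_\cC(\zeta)G_t\|_t\to0$ as $t\to\infty$, locally uniformly in $\zeta$.
\end{lemma}

\begin{proof}
For $t\le1$, the field $v-\bar v$ is bounded. Since the supports are disjoint, $|\Sigma|_t\le Ce^{-c/t}$. So $U(t,1)\zeta$ solves \eqref{S} up to a source of size $O(t^{\gamma+1/3})$. Lemma \ref{linest}(ii) and contraction give the solution for small $t$.

For $t>0$ the velocity has finite energy. Hence it is global, and $\sqrt t\|u\|_\infty\to0$ as $t\to\infty$ \cite{Kato}. Write the right-hand side of \eqref{S} as $(u+v)\cB S+\Sigma$. For $t\ge1$ we have $\sqrt t\|v\|_\infty\le Ct^{-1}$ and $|\Sigma|_t\le Ct^{-2}$. So \eqref{heat} first gives $\|S\|_t\le Ct^{-3/4}$, and then Lemma \ref{linest}(i) gives $\|S\|_t\le Ct^{-1}$.

The right-hand side of \eqref{S} now has $|\cdot|_t$ norm $O(t^{-2})$, and its spatial integral is $\int u^2$. Duhamel's formula gives the asymptotics. Analyticity and local uniformity follow from \eqref{glob} with background $u$.
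\end{proof}

\begin{lemma}\label{const}
For any $\cC$ and $c\in\C$ there are balanced configurations $\cC_\rho$ such that $F_{\cC_\rho}\to F_\cC+c$ in $C^\infty_{loc}(E)$ as $\rho\to\infty$.
\end{lemma}

\begin{proof}
Take vortices $d_i=\nabla^\perp\psi_i$, $i=1,2,3$, with centers $a_i$, in disjoint discs away from $0$. Let $m_i=\int\psi_i$. Since $\int_0^\infty e^{2t\Delta}dt=-\frac12\Delta^{-1}$, the mean value property gives
\[
2\int_0^\infty\!\!\int e^{t\Delta}d_1\,e^{t\Delta}d_2=-4\int\psi_1\,\bar\partial^2\Delta^{-1}\psi_2=\frac{m_1m_2}{\pi(\bar a_1-\bar a_2)^2}.
\]
We can make this equal to $c$ with $m_1=-m_2$. Add to $\cC$ the vortices $\rho^{-2}d_1(x/\rho)$, $\rho^{-2}d_2(x/\rho)$ and $\rho^{-3}d_3(x/\rho)$. The third has an angular momentum independent of $\rho$, which we choose so that the result is balanced.

Let $V=V_1+V_2+V_3$ be their heat flow. Then $\|V\|_\infty\le C\rho^{-2}$ and $[\sqrt t\|V\|_\infty]_{(0,\infty)}\le C\rho^{-1}$. Let $S_\rho$ solve the heat equation with source $2V_1V_2$ and zero initial value. Then
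\[
\lim_{t\to\infty}\int S_\rho=c,\qquad t\|S_\rho\|_t\le Ce^{-c'\rho^2/t}.
\]
The sum $S_{\cC,\zeta}+S_\rho$ solves the equation for $\cC_\rho$ up to the source
\[
2uV+2(u+V)\cB S_\rho+(\cB S_\rho)^2+2V_3(V_1+V_2).
\]
Its $\|\cdot\|_*$ norm tends to zero, by the bounds above and by the separation of supports for $t\le1$. We conclude by \eqref{glob} and contraction.
\end{proof}

\subsection{A non-degenerate output}
We call a smooth map $\Phi:\R^2\to\R^2$ \emph{non-degenerate} if $D\Phi$ is invertible at $0$ and at two points $q_1,q_2$ for which the following hold:
\begin{itemize}
\item $\nabla\det D\Phi(q_1)\ne0$;
\item $D\Phi(q_2)$ is neither conformal nor anticonformal;
\item $D^2\Phi(q_2)(\xi,\xi)$ is not parallel to $D\Phi(q_2)\xi$ for some $\xi$.
\end{itemize}
This condition is open in $C^2_{loc}$ and is unchanged by dilations.

\begin{proposition}\label{nondeg}
There exist $\cC$, $h$ and $x_0$, with $h=0$ near $x_0$, such that $\Phi=F_\cC\circ P_hJ$ is non-degenerate.
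\end{proposition}

\begin{proof}
By Lemma \ref{entry}, it suffices to make $F_\cC\circ\iota$ non-degenerate. Let $u=v+w$ be the exit solution for the single vortex $\chi\bar u_0$ and $\zeta=\iota(q)$. By uniqueness it is invariant under rotation by $2\pi/m$. Since $m\ge3$, it follows that $\int u^2=0$, and that its vorticity $\omega$ satisfies $\int z^j\omega=0$ for $0\le j<m$ and for $j=m+1$. Set
\[
M(t,q)=\int z^m\omega\,dx .
\]

\textbf{Step 1: Moments.}
Let $\omega'=\curl w$ and $I_j=\int(|x|^2+t)^{j/2}|\omega'|$. We have
\[
\partial_t\omega'-\Delta\omega'+u\cdot\nabla\omega'=-w\cdot\nabla\curl v,\qquad\|u\|_\infty\le Ct^{-1/2}.
\]
Therefore
\[
I_j'\le Cj^2t^{-1/2}I_{j-1}+\|w\|_\infty\int(|x|^2+t)^{j/2}|\nabla\curl v| .
\]
For $t\le1$, parabolic regularity gives $I_0+\sqrt t\|w\|_\infty+t\|\omega'\|_\infty\le Ct^\gamma$. By induction, using truncated weights, we obtain for $j\ge1$
\begin{equation}\label{mom}
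I_j\le C_jt^{\gamma+1/3}\quad(t\le1),\qquad I_j\le C_jt^{j/2}\quad(t\ge1).
\end{equation}
These bounds are locally uniform in $q$. They also hold for the derivatives in $q$, which solve equations of the same form.

The derivative of $M$ at $q=0$ is not identically zero in $t$. This follows from Lemma \ref{multipole} with the upper sign, applied to the derivative of $\omega$.

For large $|q|$, the contraction in Lemma \ref{exit} works up to the time $t_q=c|q|^{-1/\gamma}$, with $\|S\|_t\le C|q|t^\gamma$. Up to that time the moments of $\omega'$ are bounded uniformly in $q$. So $\int\br x^m|\omega(t_q)|\le C\log|q|$, the logarithm coming from $\curl v$. Afterwards $\|\omega\|_1$ decreases, and
\[
\|u(t)\|_\infty\le C\|\omega(t_q)\|_1(t-t_q)^{-1/2}
\]
with an absolute constant \cite{CL}. The moment inequalities for $\omega$ then give
\begin{equation}\label{polylog}
|M(t,q)|\le C\br t^{m/2}\log^{m+1}(2+|q|),
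\end{equation}
with $C$ independent of $q$.

\textbf{Step 2: A distant vortex.}
Let $\psi=\epsilon\Delta^L\psi_0$, where $\psi_0\in C_c^\infty$ is radial and $L$ is large in terms of $m$. Let $V_0=e^{t\Delta}\nabla^\perp\psi$. Then $\br x^2V_0=O(\br t^{1-L})$ in $L^1\cap L^\infty$. Let $\cC$ consist of $\chi\bar u_0$ and $\nabla^\perp\psi(\cdot-\rho)$, where $\rho>0$ is large.

The far field of $u$ is $i\overline M/(2\pi\bar z^{m+1})$, and we let the new vortex move with it. Define $Y(0)=\rho$, with $\dot Y=i\overline M/(2\pi\rho^{m+1})$ for $t\le\rho$ and $\dot Y=0$ afterwards. Then $Y-\rho\to0$ uniformly as $\rho\to\infty$. Put $V=V_0(\cdot-Y,t)$, so that $\partial_tV-\Delta V=\cB(2\dot YV)$. By uniqueness, the exit velocity for $\cC$ is $u+V+\cB S'$, where
\[
\partial_tS'-\Delta S'=2(u+V)\cB S'+(\cB S')^2+2(u-\dot Y)V .
\]
Since $\int u^2=\int V^2=\int V=0$, we have $F_\cC(\iota(q))=\lim_{t\to\infty}\int S'$.

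Let $\varsigma=-i(m+1)\overline M/(2\pi)$. We claim that
\begin{equation}\label{src}
\big\|\rho^{m+2}(u-\dot Y)V-\varsigma\,(\bar zV_0)(\cdot-\rho)\big\|_*\to0\qquad(\rho\to\infty).
\end{equation}
Times $t\ge\rho$ are negligible because $L$ is large. Let $t\le\rho$. The field $V$ outside the disc $|z-\rho|<\rho/2$, and the field $v$ inside it, carry a factor $e^{-c\rho^2/t}$. Inside this disc, compute $w$ by the Biot--Savart law, splitting $\omega'$ at $|x|=\rho/4$.

The outer part has $L^1$ norm at most $C\rho^{-j}I_j$. Its contribution to $\|wV\|_1$ is of that order, and its velocity is at most $C(\rho^{-j}I_j\|\omega'\|_\infty)^{1/2}$. With $j=2m+8$, it is negligible by \eqref{mom}. For the inner part we use the multipole expansion and the vanishing moments. It contributes
\[
\dot Y+\rho^{-m-2}\varsigma\,(\bar z-\rho)+O\big(\rho^{-m-3}\br{z-\rho}^2(I_m+I_{2m+8})\big).
\]
This proves \eqref{src}.

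Let $S^\infty$ solve
\[
\partial_tS-\Delta S=2V_0\,\cB S+2\varsigma\bar zV_0,\qquad S(0)=0 .
\]
By \eqref{mom}, $\|S^\infty\|_t\le C\min(t^{\gamma+1/3},t^{-1})$. So $\|u\,\cB S^\infty(\cdot-\rho)\|_*\to0$ by dominated convergence. Estimate \eqref{glob} holds for the background $u+V$, uniformly in $\rho$. Hence $\rho^{m+2}S'-S^\infty(\cdot-\rho)$ tends to zero in the norm of \eqref{glob}. The same argument applies after differentiation in $q$. We conclude that
\[
\rho^{m+2}F_\cC\circ\iota\to\Psi\quad\text{in }C^2_{loc},\qquad\Psi(q)=\int_0^\infty K(t)\varsigma(t,q)\,dt .
\]
Here $K(t)=O(\br t^{1-L})$ is the final value of $\int S$ caused by the impulse $2\bar zV_0$ at time $t$. The response is complex-linear in $\varsigma$ by rotational symmetry.

\textbf{Step 3: The kernel.}
The first-order term of $K$ in $\epsilon$ is $2\int\bar zV_0=0$. The second-order term is the variation of the quantity
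\[
\int_0^\infty\!\!\int(e^{t'\Delta}V_0)^2\,dx\,dt'=-\frac1{8\pi^2}\int\frac{|\widehat{\curl V_0}|^2}{\xi\,\bar\xi^{\,3}}\,d\xi
\]
when the vorticity at time $t$ is transported by $\dot z=\varsigma\bar z$. This moves the frequencies by $\dot\xi=-\varsigma\bar\xi$. The derivative of $\xi^{-1}\bar\xi^{-3}$ along this field has angular mean $\varsigma|\xi|^{-4}$. Hence
\begin{equation}\label{K}
K(t)=-\tfrac12\|e^{t\Delta}\psi\|_2^2+O(\epsilon^3\br t^{1-L}).
\end{equation}
Suppose that $\int\|e^{t\Delta}\psi\|_2^2\,D_q\varsigma(t,0)\,dt$ vanished for all $\psi_0$. Concentrating $\widehat\psi_0$ near circles would show that the Laplace transform of $D_q\varsigma(\cdot,0)$ vanishes. This contradicts Step 1. So we can fix $\psi_0$ and a small $\epsilon$ with $D\Psi(0)\ne0$.

\textbf{Step 4: Nonlinearity.}
By Lemma \ref{entry}(i), either $\Psi$ or $\overline\Psi$ has the form $qf(|q|)$, with $f(0)\ne0$. We may work with that map. By \eqref{polylog}, $f(r)\to0$ as $r\to\infty$. The Jacobian is $\mathcal J=(r^2|f|^2)'/(2r)$.

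Let $[0,r_*)$ be the maximal interval on which $\mathcal J>0$. If $\mathcal J$ or $|f|$ were constant there, then both would be, and $r_*=\infty$. This contradicts $f\to0$. So there are $q_1,q_2\in(0,r_*)$ with $\mathcal J'(q_1)\ne0$ and $|f|'(q_2)\ne0$.

At $q_2$ the $\bar\partial$ derivative is $q_2f'/2\ne0$, while $\mathcal J>0$. The first and second derivatives in the direction $i$ are $if$ and $f'$. They are not parallel, because $|f|'\ne0$. Thus $\Psi$ is non-degenerate, and so is $F_\cC\circ\iota$ for large $\rho$.
\end{proof}

\section{The datum and the passage between scales}\label{sec4}

Fix $h$ and $x_0$ as in Proposition \ref{nondeg}. Let balanced configurations $\cC_j$ and numbers $\kappa_j\in\C\setminus\{0\}$ be given for $j\in\mathbb Z$, periodically with period $N$. For large $n$ put
\[
\ell=\lambda_0^n,\qquad\Lambda_j=(\mu_n/|\kappa_j|)^{1/2}.
\]
Up to powers of $\log\ell$, the number $\Lambda_j$ has size $\ell^\gamma$.

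We introduce Cartesian frames indexed by $j$. Each has its own unit of length, whose square is its unit of time, and fields transform between frames by the Navier-Stokes scaling. The unit of frame $j+1$ is $\ell\Lambda_j$ times that of frame $j$. The origin of frame $j$ has coordinate $x_0$ in frame $j+1$. The axes are turned so that a stress acquires the factor $\kappa_j/|\kappa_j|$ on passing from frame $j$ to frame $j+1$.

In frame $j$, \emph{stage $j$} is the field
\[
\chi(x/\ell)h(x)+\ell^{-1}\sum_id_i(x/\ell),
\]
where the $d_i$ are the smooth vortices of $\cC_j$. Let $u_0$ be the sum of all stages.

For large $n$, all earlier stages lie in a small disc about $x_0$ on which $h=0$. So all the vortices have disjoint supports. The similarity that takes frame $0$ to frame $N$ has a unique fixed point, where the stages accumulate. We take this point as the origin of $\R^2$, and we use the unit of frame $0$. Then $u_0$ is smooth away from the origin and invariant under a transformation \eqref{scaling}. If the arguments of the $\kappa_j$ are rational multiples of $\pi$, then $R$ has finite order.

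Consider \eqref{S} for $v=e^{t\Delta}u_0$. Let $\cR_j$ be the map that takes $\mu_nS(1)$, measured in frame $j$, to $\mu_nS(1)$, measured in frame $j+1$.

\begin{proposition}\label{stage}
On any bounded subset of $X$, the map $\cR_j$ is defined for large $n$. As $n\to\infty$, it converges there, uniformly with all derivatives, to
\[
Z\mapsto J\big(\kappa_jF_{\cC_j}(P_hZ)\big).
\]
The norm $\|S\|_t$ is bounded during the passage.
\end{proposition}

\begin{proof}
We drop the index $j$. Besides frame $j$ we use \emph{exit units}, which are $\ell$ times larger, with time $\tau=t/\ell^2$.

In exit units, the sum of the stages up to $j$ is compactly supported and has integral zero. It differs from $\cC$ by $O(\ell^{-1})$ in $L^1$. Since $\cC$ is balanced and divergence-free, its first moments vanish. Hence the heat flow $v^0$ of this sum satisfies
\begin{equation}\label{bal}
\tau^{-1/2}\|v^0\|_1+\tau^{1/2}\|v^0\|_\infty\le C(\ell^{-1}\tau^{-1}+\tau^{-3/2})\qquad(\tau\ge1).
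\end{equation}
The products of distinct vortices within $v^0$ contribute $O(\tau^{-2})$ to $|\Sigma|_\tau$. Let $\eta>0$ be much smaller than the constant $c_0$ in \eqref{Lev}.

\textbf{Step 1: Linear growth, $1\le t\le\ell$.}
Here $\sqrt t\|v-e^{t\Delta}h\|_\infty\le C\ell^{-1/2}$. By \eqref{bal} for stage $j-1$, the terms of $\Sigma$ that involve an earlier stage are $O(\mu_n^{-1}\ell^{-1}t^{-1})$. The other terms involve vortices at distance at least $c\ell$, and their sum is $O(e^{-c\ell})$.

Lemma \ref{linest}(ii) gives $\|S\|_t\le C\mu_n^{-1}t^{\gamma+\eta}$, so the quadratic term is negligible. Comparing with the linear solution and using \eqref{Lev}, we find
\[
\|S(\ell)-\mu_n^{-1}U(\ell,1)\Pi_hZ\|_\ell\le C\ell^{-\gamma-c_0}.
\]

\textbf{Step 2: Exit, $\ell^{-1}\le\tau\le T$.}
In exit units, the linear solution in the last display is $U(\tau,1)\zeta_n$, where
\[
\zeta_n=\mu_n^{-1}\cT^n\Pi_hZ\to P_hZ .
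\]
So $S-S_{\cC,\zeta_n}$ has norm $O(\ell^{-\gamma-c_0})$ at $\tau=\ell^{-1}$.

For $\ell^{-1}\le\tau\le1$, the backgrounds of these two solutions differ by at most $C(\ell^{-1}\tau^{-1}+\Lambda^{-1})$ in $L^\infty$. Also $\|S_{\cC,\zeta_n}\|_\tau\le C\tau^{\gamma-\eta}$. Their terms $\Sigma$ differ by $O(\ell^{-1}e^{-c/\tau}+\mu_n^{-1})$.

Apply Lemma \ref{linest}(ii) to the difference, with $\gamma'=\gamma+\eta$. The initial error and the sources are all bounded by negative powers of $\ell$ in the weighted norms. Contraction then shows that the difference tends to zero at $\tau=1$. By continuous dependence the same holds at any fixed $\tau=T$.

\textbf{Step 3: Diffusion, $T\le\tau\le\Lambda^2$.}
Write $v=v^0+v^+$, where $v^+$ comes from the later stages. We have $\|v^+\|_\infty\le C\Lambda^{-1}$. Moreover, $v^+$ differs by $O(\ell^{-1}\Lambda^{-1})$ from the heat flow of the vortex $h$ of frame $j+1$. In particular, Lemma \ref{linest}(i) applies on this interval, with a constant independent of $n$ and $T$.

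By \eqref{bal}, on this interval
\[
\big[\tau|v^0v^+|_\tau\big]\le C(\ell^{-1}+\Lambda^{-1}\log\Lambda).
\]
The products within $v^+$ contribute $O(\Lambda^2e^{-c\ell^2})$. Thus $[\tau|\Sigma|_\tau]\le C/T+o(1)$.

Let $F=F_\cC(P_hZ)$. Let $S^*$ be the solution of the linear equation whose background is the heat flow of that vortex $h$, and whose initial value is $F\delta_0$. As $n\to\infty$, $S^*(T)\to FG_T$. By Step 2 and Lemma \ref{exit}, $T\|S-S^*\|_T$ is small if first $T$ and then $n$ is large.

As long as $\tau\|S\|_\tau$ is bounded, the terms $v^0\cB S$ and $(\cB S)^2$ also contribute $O(1/T)$. Lemma \ref{linest}(i) and contraction therefore give $\Lambda^2\|S-S^*\|_{\Lambda^2}\to0$. In frame $j+1$, the final value of $S^*$ is
\[
\Lambda^{-2}J(\kappa F/|\kappa|)=\mu_n^{-1}J(\kappa F).
\]

All the estimates are uniform for $Z$ in a small complex neighborhood of a bounded real set. Indeed, $\zeta_n$ then stays near a compact subset of $E$. Cauchy's estimates give the convergence of derivatives.
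\end{proof}

\section{Proof of the main theorems}\label{sec5}

Let $\Phi$ be the map of Proposition \ref{nondeg}. A \emph{word} is a map
\[
A_N\circ\Phi\circ\cdots\circ A_1\circ\Phi\circ A_0,\qquad N\ge1,
\]
where each $A_i$ has the form $q\mapsto\kappa q+c$ with $\kappa\in\C\setminus\{0\}$ and $c\in\C$.

\begin{lemma}\label{words}
Every orientation-preserving diffeomorphism $g$ of $\R^2$ can be approximated in $C^k$ on any closed disc, for any $k$, by words with $A_0(0)=0$.
\end{lemma}

\begin{proof}
Call a smooth map on an open set \emph{attainable} if it is a $C^\infty_{loc}$ limit of words. Compositions and limits of attainable maps are attainable. By rescaling, each linear map $D\Phi(q)$ is attainable.

The singular value decomposition shows that $B^{-1}\in\C^*B\,\C^*$ for every invertible $2\times2$ matrix $B$. So the attainable invertible linear maps form a closed group. It contains $\C^*$ and $D\Phi(q_2)$. Since $SO(2)$ is a maximal subgroup of $SL_2(\R)$, it contains $GL_2^+(\R)$.

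Let $\mathfrak g$ be the set of smooth vector fields whose local flows are attainable in both time directions. By the product formulas for sums and commutators of flows, $\mathfrak g$ is a closed Lie algebra. It contains the affine fields. For $q=q_1,q_2$, and for $\epsilon$ of either sign, the map
\[
\xi\mapsto\epsilon^{-1}D\Phi(q)^{-1}\big(\Phi(q+\epsilon\xi)-\Phi(q)\big)=\xi+\epsilon Q_q(\xi)+O(\epsilon^2)
\]
is attainable. Its iterates converge to the flow of the quadratic field $Q_q$, so $Q_q\in\mathfrak g$.

For $j\ge2$, the homogeneous fields of degree $j$ are the sum of two inequivalent irreducible $SL_2(\R)$-modules. One consists of the divergence-free fields, and the other of the fields parallel to $\xi$. By non-degeneracy, $\div Q_{q_1}\ne0$ and $Q_{q_2}$ is not parallel to $\xi$. Hence $\mathfrak g$ contains all quadratic fields. The brackets
\[
[\xi_2^2\partial_2,\xi_2^j\partial_1]=j\xi_2^{j+1}\partial_1,\qquad[\xi_2^j\partial_1,\xi_1^2\partial_1]=2\xi_1\xi_2^j\partial_1
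\]
give all polynomial fields by induction. So $\mathfrak g$ contains every smooth field.

The map $g$ is joined to the identity by a smooth isotopy, obtained from $g(tq)/t$ and a path of affine maps. On a disc it is therefore a limit of compositions of flows, so it is attainable. Finally, write $g=g'\circ D\Phi(0)^2$. The first factor is attainable, and the second is a limit of words with $A_0(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{univ}]
\textbf{Step 1: The return map.}
Let $D'$ be a larger disc whose interior contains $\overline D$. Approximate $g$ in $C^{k+1}(D')$ by a word with $A_0$ linear, in which all rotation angles are rational multiples of $\pi$. Its conjugate by $A_0$ has the form
\[
\big(\kappa_{N-1}(\Phi+c_{N-1})\big)\circ\cdots\circ\big(\kappa_0(\Phi+c_0')\big)
\]
with complex constants $c_0',c_1,\dots,c_{N-1}$. By Lemma \ref{const}, choose balanced configurations $\cC_j$ such that the maps $F_{\cC_j}\circ P_hJ$ approximate these translates of $\Phi$. Build $u_0$ as in Section \ref{sec4}, and put $\cR=\cR_{N-1}\circ\cdots\circ\cR_0$. On velocities, $\cR$ is the map $u(1)\mapsto(\cS u)(1)$.

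The map $J$ is injective, because $D\Phi(0)$ is invertible. Write $Z=J(A_0q)+y$, with $y$ in a closed complement of $J(\C)$. By Proposition \ref{stage}, $\cR$ converges to a smooth map $(q,y)\mapsto(\hat g(q,y),0)$, where $\hat g(\cdot,0)$ is close to $g$.

Restrict $y$ to a small ball, rescale that ball to the unit ball $\mathbb B$, and then take $n$ large. In this way $\cR$ is as close as we wish to $(q,y)\mapsto(g(q),0)$ in $C^{k+1}(D'\times\mathbb B)$. We cut off the difference in the variable $q$ outside a neighborhood of $\overline D$. This extends $\cR$ to $\R^2\times\mathbb B$. It does not affect orbits starting in $\overline D\times\mathbb B$, since that set is forward invariant.

\textbf{Step 2: The attracting surface.}
The contraction in $y$ is arbitrarily strong compared with the derivatives of $g^{\pm1}$. The graph transform \cite{HPS} therefore gives an invariant graph $y=\mathsf y(q)$, small in $C^k$. On this graph $\cR$ induces a diffeomorphism $\tilde g$ that is $C^k$-close to $g$. Set
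\[
V_q=e^\Delta u_0+\mu_n^{-1}\cB\big(J(A_0q)+\mathsf y(q)\big).
\]
Since $P_h$ vanishes on the kernel of $\cB$, the map $\cB J$ is injective. Hence $q\mapsto V_q$ is an embedding, which proves (i).

A point of $\bigcap_i\tilde g^i(\overline D)$ has its full orbit in $\overline D$. Joining the corresponding passages gives a solution of \eqref{S} for all $t>0$, with $\|S\|_t\le C$. This is the bound in Definition \ref{def}, and smoothness follows from parabolic regularity. Continuous dependence on finite time intervals gives (ii).

\textbf{Step 3: The asymptotic phase.}
In the coordinates $q$ and $y'=y-\mathsf y(q)$, we have $\cR=(\tilde g(q),0)+e(q,y')$. Here $e(q,0)=0$, and $\epsilon=\|e\|_{C^2}$ is as small as we wish. Write $\cR^i=(q^{(i)},y^{(i)})$. By induction,
\[
\|Dq^{(i)}\|\le C^i,\qquad\|y^{(i)}\|_{C^1}\le C(C\epsilon)^i .
\]
The first two derivatives of $\tilde g^{-i}$ are at most $C^i$, where $C$ depends only on $g$. Therefore the maps $\pi_i=\tilde g^{-i}\circ q^{(i)}$ satisfy $\|\pi_{i+1}-\pi_i\|_{C^1}\le(C\epsilon)^{i+1}$.

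Their limit $\pi$ is $C^1$-close to the projection onto $q$, and $|q^{(i)}-\tilde g^i\circ\pi|\le(C\epsilon)^{i+1}$. Restricting $\pi$ to a small ball about $Z=0$ proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use two classical results. First, there is a map $g$ as in Theorem \ref{univ} that has an infinite, topologically mixing hyperbolic attractor in $D$, whose basin contains $0$ \cite{Ply}. These properties persist under $C^1$-small perturbations, and a fixed neighborhood of $0$ remains in the basin.

Second, such an attractor of a $C^2$ diffeomorphism $\tilde g$ carries an invariant probability measure $\nu$ with the following properties \cite{Rue}, \cite[Chapter 4]{Bow}.
\begin{itemize}
\item It has full support and no atoms, it is mixing, and it has positive entropy.
\item We have $\tilde g^i_*\nu_0\to\nu$ for every absolutely continuous probability measure $\nu_0$ on the basin.
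\item The orbit of Lebesgue-almost every point of the basin is equidistributed for $\nu$.
\end{itemize}
Moreover, periodic points are dense in the attractor.

Apply Theorem \ref{univ} to $g$, with $k=2$ and small $\delta$. Replace $\cS$ and $\tilde g$ by a common power, so that $R=I$. Let $\mathbf P$ be the image of $\nu$ under $q\mapsto u_q$. Then (i) follows from Theorem \ref{univ}(ii).

Choose a plane in $X$ on which $D\pi(0)$ is invertible. Take $r_0$ so small that $D\pi$ is invertible on all nearby planes, throughout the ball of radius $r_0$. A Gaussian measure of full support has a dense Cameron--Martin space, so that space contains one of these planes. The conditional measures on the translates of this plane have densities, and $\pi$ is a local diffeomorphism on each translate. Hence the law of $\pi S$ is absolutely continuous, and it is carried by the basin.

It follows that $\tilde g^n(\pi S)$ converges in law to $\nu$, and that its orbit is almost surely equidistributed. Let $\tilde u$ be the solution with $\tilde u(1)=e^\Delta u_0+\cB S$. By Theorem \ref{univ}(iii) and continuous dependence, the law of $\cS^n\tilde u$ converges to $\mathbf P$ on every interval $[\lambda^{-2i},\lambda^{2i}]$. Almost surely, so do the empirical measures.

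Finally, $u^n(t)=(\cS^n\tilde u)(t+\lambda^{-2n})$, and this time shift does not affect either limit. By scaling,
\[
\|u_0^n-u_0\|_p=\lambda^{n(1-2/p)}\|e^\Delta u_0-u_0+\cB S\|_p\to0\qquad(1\le p<2).
\]
This proves (ii) and (iii).
\end{proof}

\appendix
\section{Proof of Lemma \ref{profile}}\label{app}

The angular velocity of a vortex evolves by the radial heat equation in $\R^4$. Write $\rho=|x|$ and $\Delta_4=\partial_\rho^2+3\rho^{-1}\partial_\rho$. Let $p=-2+i\beta$ and $T=\beta^2t/\rho^2$. For a function $\phi(T)$ we have
\[
(\partial_t-\Delta_4)(\rho^p\phi)=\rho^{p-2}\big(\beta^2\phi'-(p-2T\partial_T)(p+2-2T\partial_T)\phi\big).
\]
The leading part of the bracket in $\beta$ is $\beta^2(\phi'+\phi)$. Take
\[
\phi=e^{-T}\Big(1+\sum_{j=1}^4\beta^{-j}P_j(T)\Big).
\]
The terms of orders $\beta,1,\beta^{-1},\beta^{-2}$ vanish if each $P_j'$ equals a polynomial determined by the earlier ones. We solve these equations with $P_j(0)=0$. The remaining error is at most
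\[
C\beta^{-3}\rho^{-4}e^{-T/2}\le C\beta^{-3}(\rho^2+t)^{-2}.
\]

For $0<t'<t$ we have, in $\R^4$,
\[
e^{(t-t')\Delta_4}(\rho^2+t')^{-2}\le C(\rho^2+t)^{-2}\log(2+t/t').
\]
Duhamel's formula therefore gives
\[
|e^{t\Delta_4}\rho^p-\rho^p\phi|\le C\beta^{-3}(\rho^2+t)^{-1}\le C\beta^{-1}(\rho^2+\beta^2t)^{-1}.
\]
The same bound holds for $\rho^p(\phi-e^{-T})$. Multiplying by $\beta^2t$, setting $\rho=\beta\sqrt t\,r$ and taking real parts proves the lemma. \qed

\end{document}
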